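\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Uniform Ordering of Energy Levels in Heisenberg Ferrimagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E(S)$ be the lowest energy with total spin $S$ of a bipartite Heisenberg magnet whose sublattice spins differ by $S_0>0$. The Lieb--Mattis theorem gives $E(S_0+1)>E(S_0)$ in finite volume. Spin-wave theory and numerical work predict that this difference, the optical gap, does not close as the volume grows. We prove the prediction for every connected periodic model in the Lieb--Mattis class, with arbitrary spins and coupling strengths and in every dimension. This includes all alternating spin chains, in particular the spin-$(1,\frac12)$ chain. It follows that the magnetization curve starts with a plateau, on which the ground state is unique and uniformly gapped. The proof combines a path integral representation with correlation inequalities derived from stable polynomials.
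\end{abstract}

\section{Introduction}

A ferrimagnet is an antiferromagnet whose two sublattices carry different amounts of spin. Lieb and Mattis \cite{LM} showed that its ground state has total spin equal to the imbalance $S_0$, and that the lowest energy $E(S)$ increases strictly for $S\ge S_0$. Their argument uses the Perron--Frobenius theorem and gives no lower bound on the level spacing.
\medskip

In 1997, Pati, Ramasesha and Sen \cite{PRS} and Brehmer, Mikeska and Yamamoto \cite{BMY} predicted that a ferrimagnetic chain has two branches of excitations. The branch that lowers the spin is gapless, and the branch that raises it has a gap. For the alternating spin-$(1,\frac12)$ chain with unit coupling, Yamamoto, Brehmer and Mikeska \cite{YBM} estimated this gap as $1.75914(1)$, and they argued that the same picture should hold for any Heisenberg ferrimagnet. The gap appears as a plateau in the magnetization curve; see \cite{Ivanov} for a review.
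\medskip

The rigorous results known to us do not reach this statement. Ferrimagnetic long-range order is known \cite{Tian}. The condition of Oshikawa, Yamanaka and Affleck \cite{OYA} says where a plateau may occur, but does not produce one. Perturbation theory \cite{Yarotsky} applies when the unit cells are weakly coupled. The recent proof of the spin-one Haldane gap \cite{Haldane} and its extensions \cite{Lu} rest on finite-size certificates for individual models. Closest to our methods are the Lee--Yang gap bounds of Bravyi, Gosset, Liu and Wong \cite{BGLW}, Rayudu and Takahashi \cite{RT}, and Wei \cite{Wei}; see also \cite{BU}. For an antiferromagnet these bounds need a \emph{staggered} external field, and they vanish with it. A uniform field has the wrong sign on one sublattice.
\medskip

The purpose of this paper is to prove the optical gap for all periodic ferrimagnets in the Lieb--Mattis class. We use the loop representation of T\'oth \cite{Toth} and Aizenman--Nachtergaele \cite{AN,Ueltschi}. There the excess spin is carried by paths that run forward through all of imaginary time, and a spin-raising excitation is a path that runs backward. A backward path is destroyed when it meets a forward one. The difficulty is that it might stay inside a region that the forward paths avoid. We must show that such regions are very unlikely, without any small parameter.
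\medskip

We do this by improving a weak estimate twice. A counting argument first shows that paths have a polynomial tail with a small exponent. It borrows from matching theory the principle that expansion yields short augmenting paths \cite{LN}. We then upgrade this to summability of the transverse correlation, and finally to decay faster than any power. A square-root version of the Simon--Lieb inequality \cite{Simon,Lieb} turns the last statement into a gap. The required correlation inequalities come from the Lee--Yang property of the Heisenberg model \cite{Asano,SF}, in the framework of stable polynomials \cite{BB}. The use of stability to obtain negative dependence goes back to \cite{BBL}. To our knowledge it also enters the recent proof of spontaneous magnetization in the ferromagnet \cite{Ferro}.
\medskip

The paper is organized as follows. Section \ref{SecMain} recalls the Lieb--Mattis theorem and states our results. Section \ref{SecPath} sets up the path integral, and Section \ref{SecIneq} derives the correlation inequalities. Section \ref{SecGap} reduces Theorem \ref{Gap} to a decay estimate, which is proved in Sections \ref{SecSum} and \ref{SecDecay}. Section \ref{SecPlateau} proves Theorem \ref{Plateau}, and Section \ref{SecRem} collects remarks. Two appendices contain the construction of the path measure and the proof of stability.

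\section{Main Results}\label{SecMain}

\subsection{Previous Studies}

Let $d\ge1$, and let $U=U_A\sqcup U_B$ be a finite set with both parts nonempty. Each site $(z,u)\in\Z^d\times U$ carries a spin of size $s_u\in\{\frac12,1,\frac32,\dots\}$. It belongs to the sublattice $A$ or $B$ according as $u\in U_A$ or $u\in U_B$. The real couplings $J_{xy}=J_{yx}$, $x\ne y$, have finite range and are invariant under $\Z^d$. We assume:

\begin{description}
\item[(H.1)] $J_{xy}\ge0$ if $x$ and $y$ lie on different sublattices, and $J_{xy}\le0$ otherwise. The graph whose edges are the pairs with $J_{xy}\neq0$ is connected.
\item[(H.2)] $m:=\sum_{u\in U_A}s_u-\sum_{u\in U_B}s_u>0$.
\end{description}

On the torus $\Lambda_L=(\Z/L\Z)^d\times U$, with $L$ larger than twice the range, put
\[
H_L=\sum_{\{x,y\}}J_{xy}\,\mathbf S_x\cdot\mathbf S_y,\qquad S_0=mL^d .
\]
Let $E_L(S)$ be the lowest eigenvalue of $H_L$ with total spin $S$. The eigenspace $S^{(3)}_{\rm tot}=M$ is called the \textbf{$M$-subspace}.

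\begin{Thm}[Lieb--Mattis \cite{LM}]\label{ThmLM}
In each $M$-subspace the lowest eigenvalue of $H_L$ is simple, and its eigenvector has total spin $\max\{|M|,S_0\}$. After the spins in $B$ are rotated by $\pi$ about the third axis, this vector can be chosen strictly positive in the product basis. In particular, $E_L(S_0)$ is the ground state energy and
$E_L(S_0)<E_L(S_0+1)<E_L(S_0+2)<\cdots$.
\end{Thm}

We write $\Omega$ for the normalized ground state with $M=S_0$.

\subsection{Uniform Ordering and the Magnetization Plateau}

\begin{Thm}\label{Gap}
Assume {\bf(H.1)} and {\bf(H.2)}. There is $\gamma>0$, independent of $L$, such that
\[
E_L(S_0+j)-E_L(S_0)\ge j\gamma
\]
for every integer $j\ge1$ for which $S_0+j$ is a possible total spin.
\end{Thm}

The proof occupies Sections \ref{SecGap}--\ref{SecDecay}.

\begin{Thm}\label{Plateau}
Assume {\bf(H.1)} and {\bf(H.2)}, and let $0<h<\gamma$. For every $L$, the unique ground state of $H_L-hS^{(3)}_{\rm tot}$ is $\Omega$, and the spectral gap above it is at least $\min\{h,\gamma-h\}$. In particular, the magnetization per cell equals $m$ on the whole interval $0<h<\gamma$.
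\end{Thm}

This is proved in Section \ref{SecPlateau}.

\begin{Rem}
\begin{itemize}
\item The theorems cover the alternating spin-$(S,s)$ chain for all $S>s$ and any bond alternation. They also cover the $AB_2$ diamond chain, the Lieb and dice lattices, and mixed-spin hypercubic lattices.
\item By Theorem \ref{Plateau} and the exponential clustering theorem \cite{HK,NS}, the truncated correlations of $\Omega$ decay exponentially, uniformly in $L$.
\item The uniform spin-$\frac12$ chain is gapless, so {\bf(H.2)} is needed. Adding such a chain, uncoupled, to a ferrimagnetic one shows that connectedness is needed too.
\end{itemize}
\end{Rem}

\section{Path Integral Representation}\label{SecPath}

\subsection{Preliminaries}

Constants $c,C,\delta,\dots$ are positive and depend only on the infinite periodic model, never on $L$. The values of $c$ and $C$ may change from line to line. By Theorem \ref{ThmLM}, finitely many values of $L$ can be ignored in the proof of Theorem \ref{Gap}. We therefore take $L$ large there.

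\subsubsection*{Reduction to spin $\frac12$}
Replace each spin $s_x$ by $2s_x$ spins $\frac12$, and couple every copy of $x$ to every copy of $y$ with strength $J_{xy}$. The new model satisfies {\bf(H.1)} and {\bf(H.2)}. The old one is its restriction to the vectors that are symmetric in the copies of each site. By Theorem \ref{ThmLM}, the lowest vector of each $M$-subspace is unique and positive, hence symmetric. It thus suffices to prove both theorems for spin $\frac12$.

\subsubsection*{Cells}
By lifting a spanning tree of the quotient graph, choose a connected set of sites containing each label $u\in U$ exactly once. Its translates, the \textbf{cells}, partition $\Lambda_L$. A cell has $n_A$ sites in $A$ and $n_B$ sites in $B$, with $n_A\ge n_B+1$. Put $n_0=n_A+n_B$ and $N=|\Lambda_L|$. We write $|x-y|$ for the graph distance.

\subsubsection*{The Hamiltonian}
Rotate the spins in $B$ as in Theorem \ref{ThmLM}, and subtract the ground state energy. The resulting operator $H\ge0$ satisfies $H\Omega=0$ and
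\[
H=\text{const}-\sum_e\lambda_eT_e,\qquad \lambda_e=|J_e|/2 .
\]
If the edge $e$ lies within a sublattice, $T_e$ exchanges its two spins. Otherwise
$T_e=(|{\uparrow\downarrow}\ra+|{\downarrow\uparrow}\ra)(\la{\uparrow\downarrow}|+\la{\downarrow\uparrow}|)$.
The matrices $T_e$, $e^{-tH}$ and the raising and lowering operators $\sigma^\pm_x$ have nonnegative entries. For $t\ge 0$ set
\[
G_{xy}(t)=\la\Omega,\sigma_x^-e^{-tH}\sigma^+_y\Omega\ra\in[0,1].
\]
For an operator $O$ let $O(t)=e^{tH}Oe^{-tH}$, and write $\sigma^\pm(x,t)=\sigma^\pm_x(t)$. The symbol $\la\cdots\ra$ denotes the expectation in $\Omega$ of a product in which later times stand to the left.

\subsection{The Stationary Path Measure}

A configuration $\omega$ is a locally finite set of \textbf{links} $(e,t)$, where $e$ is an edge and $t\in\R$. Direct the line $\{x\}\times\R$ upward if $x\in A$ and downward if $x\in B$. Travel along a line in its direction. On meeting a link, cross it and continue in the direction of the new line. This divides $\Lambda_L\times\R$ into directed \textbf{strands}. A closed strand is a \textbf{loop}. A strand that runs from time $-\infty$ to time $+\infty$ is a \textbf{string}. We call $\Lambda_L\times\{t\}$ \textbf{level} $t$.

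Fix two disjoint finite sets of space-time points, the \textbf{sources} and the \textbf{sinks}. Give every string one more sink, its \textbf{terminal sink}, at time $+\infty$. A \textbf{marking} is a selection of sources and sinks with two properties. On each loop the selected points alternate between the two kinds. On each string they read source, sink, \dots, source, sink. The \textbf{weight} of a marking is $2^{-l}$, where $l$ is the number of loops containing a selected point.

\begin{Thm}\label{Path}
There is a probability measure $\Pb$ on configurations with the following properties.
\begin{itemize}
\item[\rm(i)] It is invariant under lattice translations, time shifts and $t\mapsto-t$. Almost surely every strand is a loop or a string.
\item[\rm(ii)] Given the links outside a bounded set of pairs $(e,t)$, the links inside it are stochastically dominated by the Poisson process with intensities $2\lambda_e$.
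\item[\rm(iii)] Fix distinct edges $e_1,\dots,e_r$, times $\theta_1,\dots,\theta_r$ and an event $\mathcal A$. Let $\mathcal T(\omega)\subset\R^r$ depend measurably on $\omega$. Suppose that, for each $(t_i)\in\mathcal T(\omega)$, the configuration $\omega\cup\{(e_i,t_i)\}_{i\le r}$ belongs to $\mathcal A$, and $(e_i,t_i)$ is its first link on $e_i$ after time $\theta_i$. Then
$\Ex[\operatorname{vol}\mathcal T]\le C^r\,\Pb(\mathcal A)$.
\item[\rm(iv)] For sources $v_1,\dots,v_k$ and sinks $w_1,\dots,w_k$ at finite times,
\[
\Big\la\prod_i\sigma^-(v_i)\sigma^+(w_i)\Big\ra=\Ex\big[\text{weight of the selection }\{v_i,w_i\}_{i\le k}\big],
\]
where a selection that is not a marking has weight $0$. Multiplying the weight by the number of links on $e$ during an interval $I$ corresponds to inserting $\lambda_e\int_IT_e(t)\,dt$ on the left-hand side.
\end{itemize}
\end{Thm}

This is the zero-temperature limit of the representation in \cite{Toth,AN,Ueltschi}. The proof is in Appendix \ref{AppA}. For a source $v$ and a sink $w$ put
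\begin{equation}\label{Gvw}
G(v,w)=\Pb(v\text{ precedes }w\text{ on a string})+\tfrac12\Pb(v,w\text{ lie on one loop}).
\end{equation}
By (iv), $G((x,t),(y,0))=G_{xy}(t)$ for $t>0$, and also for $t=0$ if $x\ne y$.

\subsection{Arcs and Zigzags}

For $b\in B$, the strand through $(b,t)$ goes below level $t$ and first returns to it at a site $a\in A$. This piece is a \textbf{lower arc} of level $t$, and $|a-b|$ is its \textbf{span}. Upper arcs are defined by time reflection. A site of $A$ at which no lower arc ends is \textbf{free} at level $t$. The free sites are the first visits of the strings to that level, and there are exactly $(n_A-n_B)L^d$ of them. Lower arcs and free sites depend only on the links below level $t$. A lower arc is \textbf{absorbed} at level $t'>t$ if it is not contained in a lower arc of level $t'$.

Let $x_0,\dots,x_r$ be a self-avoiding path, and let $I$ be an interval during which no link touches it. Add links $(\{x_{i-1},x_i\},t_i)$ with $t_i\in I$ such that, for $1\le i<r$,
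\begin{equation}\label{zig}
t_{i+1}>t_i\ \text{ if }x_i\in A,\qquad t_{i+1}<t_i\ \text{ if }x_i\in B .
\end{equation}
The strand that enters $\{x_0\}\times I$ now crosses these links in order, and leaves through the exit end of $\{x_r\}\times I$. We call this a \textbf{zigzag} from $x_0$ to $x_r$. Some ordering of the $t_i$ satisfies \eqref{zig}. Hence the admissible times in any interval of length $\tau$ have volume at least $\tau^r/r!$.

\section{Correlation Inequalities}\label{SecIneq}

Attach a variable $f(v)$ to each source and a variable $g(w)$ to each sink. All terminal sinks share one variable. Define the polynomial
\[
\mathcal Z(f,g)=\Ex\sum_{\text{markings}}2^{-l}\prod_{v\text{ selected}}f(v)\prod_{w\text{ selected}}g(w).
\]
Its coefficients are nonnegative and its constant term is $1$. Each monomial has the same degree in $f$ as in $g$. A polynomial is called \textbf{stable} if it has no zero at which all variables have positive real part.

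\begin{Prop}\label{Stable}
$\mathcal Z$ is stable. It remains so when some of its variables are set to zero.
\end{Prop}

The proof is in Appendix \ref{AppB}. We write $[t^k]p$ for the coefficient of $t^k$ in $p$.

\begin{Prop}\label{Ineq}
Let $f,g,g'\ge0$, and put $p(t)=\mathcal Z(tf,g)$ and $p_1(t)=\partial_\eta\mathcal Z(tf,g+\eta g')|_{\eta=0}$.
\begin{itemize}
\item[\rm(i)] $[t^k]p\le([t]p)^k/k!$.
\item[\rm(ii)] For sources $v_1,v_2$ and sinks $w_1,w_2$ at finite times, write $G_{ij}=G(v_i,w_j)$. Then
\[
\big\la\sigma^-(v_1)\sigma^-(v_2)\sigma^+(w_1)\sigma^+(w_2)\big\ra^{1/2}\le\sqrt{G_{11}G_{22}}+\sqrt{G_{12}G_{21}} .
\]
\item[\rm(iii)] $[t]p\cdot[t^k]p_1\ge[t]p_1\cdot[t^k]p$ for all $k\ge1$.
\end{itemize}
\end{Prop}

\begin{proof}
For $t\notin(-\infty,0]$ we have $p(t)=\mathcal Z(\sqrt tf,\sqrt tg)\ne0$. Thus $p(t)=\prod_i(1+\mu_it)$ with $\mu_i>0$, which gives (i).

For (ii), take $f=(a,1/a)$ and $g=(b,1/b)$ with $a,b>0$, and let $G_4$ be the four-point function. Then $p(t)=1+t\sum f_iG_{ij}g_j+t^2G_4$ has only real zeros, so
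\[
2\sqrt{G_4}\le abG_{11}+(ab)^{-1}G_{22}+(a/b)G_{12}+(b/a)G_{21}.
\]
Minimize over $ab$ and $a/b$.

For (iii), let $x,y$ have positive real part. The zeros of $\eta\mapsto\mathcal Z(xf,yg+\eta g')$ lie in $\operatorname{Re}\eta\le0$. Its logarithmic derivative at $\eta=0$ therefore has nonnegative real part:
\[
\operatorname{Re}\frac{p_1(xy)}{y\,p(xy)}\ge0 .
\]
Fix $t=xy$ in the upper half-plane and let $\arg x\uparrow\pi/2$. This shows that the real rational function $\psi(t)=p_1(t)/(tp(t))$ has $\operatorname{Im}\psi\le0$ in the upper half-plane. Also $\psi$ is regular at $0$ and nonnegative on $(0,\infty)$. Hence
\[
\psi(t)=c_0+\sum_{i\ge1}\frac{c_i}{1+\mu_it},\qquad c_i\ge0,\qquad \sum_{i\ge0}c_i=[t]p_1 .
\]
Put $\mu_0=0$, and let $e_k$ denote the elementary symmetric polynomials. Then
$[t^k]p_1=\sum_{i\ge0}c_i\,e_{k-1}((\mu_l)_{l\ne i})$.
The inequality $e_k(\mu)\le e_1(\mu)\,e_{k-1}((\mu_l)_{l\ne i})$ completes the proof.
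\end{proof}

\begin{Coro}\label{SL}
For $t,t'>0$,
$\displaystyle\sqrt{G_{xy}(t+t')}\le3\sum_z\sqrt{G_{xz}(t)}\sqrt{G_{zy}(t')}$.
\end{Coro}

\begin{proof}
Put $G=G_{xy}(t+t')$, $b_z=G_{xz}(t)G_{zy}(t')$, $\rho_z=\la\Omega,\sigma_z^+\sigma^-_z\Omega\ra\le1$, and
\[
q_z=\la\Omega,\sigma_x^-e^{-tH}\sigma^+_z\sigma_z^-e^{-t'H}\sigma_y^+\Omega\ra .
\]
Proposition \ref{Ineq} (ii) and continuity in the times give $q_z\le(\sqrt{\rho_zG}+\sqrt{b_z})^2$. The vector $\sigma^+_y\Omega$ has one more up spin than $\Omega$, so $\sum_z(q_z-\rho_zG)=G$. With $X=\sum_z\sqrt{b_z}$ we obtain $G\le2\sqrt G\,X+X^2$. Hence $\sqrt G\le(1+\sqrt2)X$.
\end{proof}

\section{Proof of Theorem \ref{Gap}}\label{SecGap}

\subsection{Outline of the Proof}

The main work lies in the following estimate.

\begin{Thm}\label{Decay}
For every $\kappa>0$ there is $C_\kappa$, independent of $L$, such that $G_{xy}(t)\le C_\kappa t^{-\kappa}$ for all $x,y$ and all $t\ge1$.
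\end{Thm}

Section \ref{SecSum} shows that $G_{xy}(0)$ is summable, and Section \ref{SecDecay} deduces Theorem \ref{Decay} from this. Here we convert decay in time into decay in space-time by a spectral filter, as in \cite{HK,NS}, and then apply Corollary \ref{SL}.

\subsection{Proof of Theorem \ref{Gap}, given Theorem \ref{Decay}}

\begin{Lemm}\label{Space}
For every $\kappa>0$ and all $t\ge1$, we have $G_{xy}(t)\le C_\kappa(t+|x-y|)^{-\kappa}$.
\end{Lemm}

\begin{proof}
Put $r=|x-y|$. By Theorem \ref{Decay} we may assume $1\le t<\sqrt r$. Let $P$ be the spectral measure of $H$, and set
\[
\mu=\la\sigma^+_x\Omega,P(\cdot)\sigma^+_y\Omega\ra,\qquad \mu'=\la\sigma^-_y\Omega,P(\cdot)\sigma^-_x\Omega\ra .
\]
Both measures are supported in $[0,\infty)$, and
\[
D(s):=\la\Omega,[e^{isH}\sigma^-_xe^{-isH},\sigma^+_y]\Omega\ra=\int e^{-isE}\,d\mu-\int e^{isE}\,d\mu' .
\]
Always $|D(s)|\le2$. The Lieb--Robinson bound \cite{LR,NS} gives $|D(s)|\le Ce^{-cr}$ for $|s|\le cr$.

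Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Write
\[
\varphi(E):=\chi(\sqrt rE)e^{-tE}=\int\hat\varphi(s)e^{-isE}\,ds .
\]
Since $\|\varphi^{(j)}\|_1\le C_jr^{j/2}$, we have $|\hat\varphi(s)|\le C_j\min\{1,r^{j/2}|s|^{-j}\}$. As $\varphi$ vanishes on $(-\infty,0]$, it follows that for every $j\ge2$,
\[
\Big|\int\varphi\,d\mu\Big|=\Big|\int\hat\varphi(s)D(s)\,ds\Big|\le Cre^{-cr}+C_jr^{1-j/2}.
\]
By the Cauchy--Schwarz inequality,
\[
\Big|G_{xy}(t)-\int\varphi\,d\mu\Big|\le|\mu|\big([0,r^{-1/2}]\big)\le e\,\big(G_{xx}(\sqrt r)\,G_{yy}(\sqrt r)\big)^{1/2}.
\]
Now apply Theorem \ref{Decay}.
\end{proof}

\subsubsection*{Completion of the proof}
Let $\Phi(t)=3\max_x\sum_y\sqrt{G_{xy}(t)}$. Corollary \ref{SL} gives $\Phi(t+t')\le\Phi(t)\Phi(t')$. By Lemma \ref{Space} there is $t_0$, independent of $L$, with $\Phi(t_0)\le e^{-1}$. Hence $G_{xx}(nt_0)\le e^{-2n}$ for all integers $n\ge1$.

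Put $\Delta_j=E_L(S_0+j)-E_L(S_0)$. Let $\Psi_j$ be the positive normalized lowest vector of the $(S_0+j)$-subspace. By Theorem \ref{ThmLM} it satisfies $H\Psi_j=\Delta_j\Psi_j$. Positivity gives $\la\Psi_1,\sigma^+_x\Omega\ra>0$, and
$G_{xx}(t)\ge\la\Psi_1,\sigma^+_x\Omega\ra^2e^{-t\Delta_1}$.
Therefore $\Delta_1\ge2/t_0$.

Finally, place a sink at every point of level $0$ and a source at every point of level $t>0$. Let $f=g=1$ on these points, and give the terminal sinks the value $0$. By Theorem \ref{Path} (iv) and positivity, the coefficient of order $j$ of $p$ is at least $c_Le^{-t\Delta_j}$ with $c_L>0$. The coefficient of order $1$ is at most $N^2e^{-t\Delta_1}$. Proposition \ref{Ineq} (i) and the limit $t\to\infty$ give $\Delta_j\ge j\Delta_1$. This last step is valid for every $L$; it is an instance of the concavity of sector growth rates in \cite{Wei}. \qed

\section{Summability of the Transverse Correlation}\label{SecSum}

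\subsection{Main Theorem of Section \ref{SecSum}}

Define
\[
K=1+\max_x\sum_{y\neq x}G_{xy}(0).
\]
This number is finite for each $L$.

\begin{Thm}\label{Sum}
There are $C,\delta'>0$ such that $K\le C$ and $\sum_{y:\,|x-y|\ge R}G_{xy}(0)\le CR^{-\delta'}$ for all $x$ and all $R\ge1$.
\end{Thm}

In this section, arcs and free sites refer to level $0$ unless stated otherwise. We identify a site $x$ with the point $(x,0)$. The \textbf{sites of a strand} are its points on level $0$, in the order in which it visits them. They alternate between $A$ and $B$. We first prove a much weaker statement.

\begin{Prop}\label{Diam}
There is $\delta>0$ such that the following holds for $R\ge1$. The expected number of sites whose strand has two sites at distance at least $R$ is at most $CR^{-\delta}N$.
\end{Prop}

\subsection{Chains}

A \textbf{chain} of length $j$ is a sequence $\pi=(b_0;a_1,b_1,\dots,b_{j-1},a_j)$ for which there are distinct cells $\Gamma_1,\dots,\Gamma_j$ with $b_{i-1},a_i\in\Gamma_i$. We require $a_i\in A$ and $b_i\in B$ for $i\ge1$. The \textbf{root} $b_0$ may be any site of $\Gamma_1$, including $a_1$. The chain is \textbf{present} if its \textbf{endpoint} $a_j$ is free and, for $1\le i<j$, the lower arc from $b_i$ ends at $a_i$. At most $jn_0^j$ present chains of length at most $j$ have a given root, and the same bound holds for a given endpoint.

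For $0<q\le\frac12$ put $j_q=\lceil C_0\log(1/q)\rceil$, where $C_0$ is a large constant.

\begin{Lemm}\label{Hall}
Let $X\subset B$ with $|X|\ge qN/2$. In every configuration, at least $|X|/(2n_B)$ free sites are endpoints of present chains with root in $X$ and length at most $j_q$.
\end{Lemm}

\begin{proof}
Let $\mathcal C_1$ be the set of cells that meet $X$. Obtain $\mathcal C_{i+1}$ from $\mathcal C_i$ by adding every cell in which a lower arc ending in a cell of $\mathcal C_i$ starts. If the cells of $\mathcal C_i$ contain $f_i$ free sites, then
\[
n_B|\mathcal C_{i+1}|\ge n_A|\mathcal C_i|-f_i .
\]
As long as $f_i\le|\mathcal C_i|/2$, this gives $|\mathcal C_{i+1}|\ge(1+\frac1{2n_B})|\mathcal C_i|$. Since $|\mathcal C_1|\ge|X|/n_B$ and there are fewer than $N$ cells, some $i\le j_q$ has $f_i>|\mathcal C_i|/2\ge|X|/(2n_B)$. For each of these free sites, a shortest sequence of cells leading back to $\mathcal C_1$ defines the required chain.
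\end{proof}

For a present chain, let $\tau_i$ be the minimum of $1$ and the first positive time at which a link touches $\Gamma_i$. A \textbf{completion} of the chain adds, for each $i$, a zigzag from $a_i$ to $b_{i-1}$ during $(0,\tau_i)$, along a fixed path in $\Gamma_i$. Nothing is added in $\Gamma_1$ if $b_0=a_1$.

After a completion the chain is still present. The string through $a_j$ now runs through $b_{j-1},a_{j-1},\dots,a_1$ and reaches the exit end of $\{b_0\}\times(0,\tau_1)$ without passing level $1$.

\begin{Lemm}\label{Complete}
Let $\Pi(\omega)$ be a measurable choice of present chains of length at most $j_q$, with $\Ex|\Pi|\ge qN/(4n_B)$. Let $\mathcal A_\pi$ be events such that every completion of every $\pi\in\Pi(\omega)$ belongs to $\mathcal A_\pi$. Then
\[
\Ex\,\#\{\pi\text{ present, of length at most }j_q:\ \mathcal A_\pi\text{ occurs}\}\ge q^CN .
\]
\end{Lemm}

\begin{proof}
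Put $\xi_\pi=\prod_i\tau_i$. The completions of $\pi$ have volume at least $c^{j_q}\xi_\pi^{n_0}$. By Theorem \ref{Path} (iii), the left-hand side is at least $c^{j_q}\,\Ex\sum_{\pi\in\Pi}\xi_\pi^{n_0}$.

Let $\zeta_e$ be the minimum of $1$ and the first positive link time on $e$. An edge touches at most two cells. Hence $\xi_\pi^{-1/4}\le\prod_e\zeta_e^{-1/2}$, where the product runs over the at most $Cj_q$ edges touching the cells of $\pi$. This product is increasing in $\omega$. By Theorem \ref{Path} (ii), its expectation given the links below level $0$ is at most $C^{j_q}$. Summing over all present chains, we obtain
$\Ex\sum_{\pi\in\Pi}\xi_\pi^{-1/4}\le C^{j_q}N$.
H\"older's inequality with $\theta=1/(4n_0+1)$ gives
\[
\frac{qN}{4n_B}\le\Big(\Ex\sum_{\pi\in\Pi}\xi_\pi^{n_0}\Big)^{\theta}\big(C^{j_q}N\big)^{1-\theta}.
\]
Since $q\le\frac12$, every factor $C^{j_q}$ is bounded by a fixed power of $1/q$. The claim follows.
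\end{proof}

\subsection{Proof of Proposition \ref{Diam}}

We apply the two lemmas twice, to a random set $X\subset B$ with $q=\Ex|X|/N<\frac12$. We may assume $q>0$. Note that $\Ex[|X|;\,|X|\ge qN/2]\ge qN/2$. Lemma \ref{Hall} therefore supplies a family of chains, with roots in $X$ and distinct endpoints, of expected size at least $qN/(4n_B)$.
\medskip

\textbf{Step 1: long arcs.} Let $X$ be the set of starting points of lower arcs of span at least $R$. Let $Y$ be the number of these arcs that are absorbed at level $1$. Completing a chain with root in $X$ absorbs the arc that starts at its root. Lemma \ref{Complete} and the bound on the number of chains with a given root yield $\Ex Y\ge q^CN$.

Let $\Sigma(t)$ be the sum of the spans of the lower arcs of level $t$. A lower arc of level $1$ consists of lower arcs of level $0$, vertical segments, and crossings of links in $(0,1)$. Each link is crossed twice in total. Hence
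\[
\Sigma(1)\le\Sigma(0)-RY+2\,\#\{\text{links in }(0,1)\}.
\]
By stationarity and Theorem \ref{Path} (ii), $R\,\Ex Y\le CN$. Thus $q\le CR^{-\delta_1}$ for some $\delta_1>0$. By time reflection, the same bound holds for upper arcs.
\medskip

\textbf{Step 2: strands with many sites.} For an integer $w\ge1$, let $X$ be the set of $b\in B$ that are followed on their strand by at least $w$ other sites. Consider a present chain with root in $X$ and length at most $j_q$. Among the root and the next $w$ sites of its strand, at most $n_0j_q$ lie in the cells of the chain. So one of these, say $x\in\Gamma_i$, is followed by at least
\[
w':=\frac{w}{n_0j_q}-1
\]
consecutive sites outside all those cells. Replace the chain by $(x;a_i,b_i,\dots,a_j)$, which has the same endpoint.

Before completion, a strand that enters a segment $\{y\}\times(0,\tau_l)$ with $y\in\Gamma_l$ must visit the site $y$. A completion therefore leaves intact the route from the exit end at $x$ through those consecutive sites. Afterwards, the string through $a_j$ has at least $w'$ sites.

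If $w'>0$, at most $N/w'$ strings have that many sites. Lemma \ref{Complete} and the bound on the number of chains with a given endpoint give $w'\le q^{-C}$. Hence $q\le Cw^{-\delta_2}$ for some $\delta_2>0$. On a strand with at least $4w$ sites, at least a quarter of the sites belong to $X$. The expected number of sites on such strands is therefore at most $Cw^{-\delta_2}N$.
\medskip

\textbf{Step 3.} Suppose a strand has fewer than $4w$ sites, two of them at distance at least $R$. Then it contains a lower or upper arc of span at least $R/(4w)$. The expectation in the proposition is thus at most
\[
C\big(w^{-\delta_2}+w\,(R/w)^{-\delta_1}\big)N .
\]
Take $w$ to be a small power of $R$. \qed

\subsection{Proof of Theorem \ref{Sum}}

Put $O^\pm=\sum_x\sigma^\pm_x$. Since $H\ge0$, the functions $\la\Omega,O^\mp e^{-tH}O^\pm\Omega\ra$ are nonincreasing in $t\ge0$, and at $t=0$ they are at most $NK$. By translation invariance and nonnegativity of the terms,
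\begin{equation}\label{row}
\sum_yG\big((a,t),(y,0)\big)\le n_0K\qquad(a\in\Lambda_L,\ t\ne0).
\end{equation}

Fix an integer $k$ with $k\delta/2\ge d+1$. Fix a connected union $Q$ of at least $2(k+2)$ cells, whose shape does not depend on $L$. For $R\ge1$ let
\[
Y=\{y:\ R\le\operatorname{dist}(y,Q)<2R\},
\]
and define
\[
F=\sum_{x\in Q}\sum_{y\in Y}\Big(\one\{x\text{ precedes }y\text{ on a string}\}+\tfrac12\one\{x,y\text{ lie on one loop}\}\Big).
\]
Then $F\le CR^d$ and $\Ex F=\sum_{x\in Q,\,y\in Y}G_{xy}(0)$. We will bound $\Ex F$ by $K$ times a negative power of $R$.
\medskip

\textbf{Step 1: many strings meet $Q$.} Let $\mathcal G$ be the event that at least $k+1$ strings have a site in $Q$. We claim that
\begin{equation}\label{s1}
\Ex[F;\mathcal G]\ge c\,\Ex F .
\end{equation}
Use Proposition \ref{Ineq} (iii) with $f=\one_Q$ and $g'=\one_Y$, and with $g$ the indicator of the terminal sinks. Then $[t]p\le|Q|$ and $[t]p_1=\Ex F$.

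The expected number of free sites in $Q$ is at least the number of cells in $Q$. So with probability at least $1/(2n_0)$ there are at least $k+2$ of them. They lie on distinct strings, whence $[t^{k+2}]p\ge1/(2n_0)$.

A marking that contributes to $[t^{k+2}]p_1$ selects $k+1$ terminal sinks, so $\mathcal G$ occurs. It is determined by its sources and its sink $y\in Y$, and this $y$ contributes at least $\frac12$ to $F$. Thus $[t^{k+2}]p_1\le2^{|Q|+1}\Ex[F;\mathcal G]$, and \eqref{s1} follows.
\medskip

\textbf{Step 2: not all of them have a long past.} Put $w=|Q|KR^{\delta/2}$. Let $\mathcal B_1$ be the event that at least $k$ strings meet $Q$ and have at least $w$ sites before their first site in $Q$. On $\mathcal B_1$ there are at least $w^k$ markings of weight $1$ with $k$ sources in $Q^c$ and $k$ sinks in $Q$. Proposition \ref{Ineq} (i) gives $w^k\,\Pb(\mathcal B_1)\le(|Q|K)^k$. Therefore
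\begin{equation}\label{s2}
\Ex[F;\mathcal B_1]\le CR^d\,R^{-k\delta/2}\le CR^{-1}.
\end{equation}

\textbf{Step 3: a window without links.} For $0<\tau\le1$, let $\mathcal B_2$ be the event that a link touches $Q$ during $(-\tau,\tau)$. By Theorem \ref{Path} (iv),
\[
\Ex[F;\mathcal B_2]\le\sum_{e\cap Q\ne\emptyset}\lambda_e\int_{-\tau}^\tau\sum_{x\in Q,\,y\in Y}\big\la T_e(t)\,\sigma^-(x,0)\sigma^+(y,0)\big\ra\,dt .
\]
For $e=\{a,b\}$ we have $T_e\le1+\sigma_a^-\sigma_b^++\sigma^-_b\sigma^+_a$ entrywise. By Proposition \ref{Ineq} (ii) and $G\le1$, the term with $\sigma^-_a\sigma^+_b$ is at most $2G_{xy}(0)+2G((a,t),(y,0))$, and similarly with $a,b$ interchanged. Now \eqref{row} gives
\begin{equation}\label{s3}
\Ex[F;\mathcal B_2]\le C\tau K .
\end{equation}

\textbf{Step 4: reconnection.} Suppose that $\mathcal G\setminus(\mathcal B_1\cup\mathcal B_2)$ occurs and that $y\in Y$ contributes to $F$. Let $x$ be the last site in $Q$ before $y$ on the strand of $y$. At least two strings meet $Q$ and have fewer than $w$ sites before their first site in $Q$. Choose one that does not contain $y$, and let $u$ be its first site in $Q$.

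Add a zigzag from $u$ to $x$ along a fixed path in $Q$. Take its times in $(0,\tau)$ if $u\in A$, and in $(-\tau,0)$ if $u\in B$. Two pieces of strand are unaffected, because they avoid $Q\times(-\tau,\tau)$. One is the chosen string before it enters $\{u\}\times(-\tau,\tau)$. The other is the route from the exit end of $\{x\}\times(-\tau,\tau)$ to $y$. The new configuration thus belongs to the event
\[
\mathcal A(Q,y)=\{y\text{ lies on a string, one of whose first }\lceil w\rceil\text{ sites is in }Q\}.
\]
Apply Theorem \ref{Path} (iii) to each of the at most $|Q|^2$ pairs $(u,x)$. This gives
\begin{equation}\label{s4}
\Ex[F;\mathcal G\setminus(\mathcal B_1\cup\mathcal B_2)]\le C\tau^{-|Q|}\sum_{y\in Y}\Pb(\mathcal A(Q,y)).
\end{equation}

For given $\omega$ and $y$, the event $\mathcal A(Q+z,y)$ occurs for at most $|Q|\lceil w\rceil$ translations $z$. If it occurs with $y\in Y+z$, then the strand of $y$ has two sites at distance at least $R$. Averaging over the $L^d$ translations and using Proposition \ref{Diam}, we find
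\begin{equation}\label{s5}
\sum_{y\in Y}\Pb(\mathcal A(Q,y))\le CwR^{-\delta}\le CKR^{-\delta/2}.
\end{equation}

\textbf{Step 5: conclusion.} Choose $\tau=R^{-\delta/(2|Q|+2)}$. Then \eqref{s1}--\eqref{s5} give $\Ex F\le CKR^{-\delta'}$ for some $\delta'>0$. The set $Q$ contains a translate of every site. Summing over dyadic $R$, we obtain
\[
\sum_{y:\,|x-y|\ge R}G_{xy}(0)\le CKR^{-\delta'}\qquad(x\in\Lambda_L,\ R\ge1).
\]
Hence $K\le CR^d+CKR^{-\delta'}$ for every $R\ge 1$. Fix $R$ so large that the last term is at most $K/2$. As $K$ is finite, we conclude that $K\le C$, and the theorem follows. \qed

\section{Proof of Theorem \ref{Decay}}\label{SecDecay}

\subsection{Regions without Free Sites}

Fix an integer $C_1$ such that, for all $\ell\ge 1$, a cube of $\ell^d$ cells has diameter at most $C_1\ell$.

\begin{Lemm}\label{Void}
For every $\kappa>0$ there is $\ell_\kappa$, independent of $L$, such that for all integers $\ell\ge\ell_\kappa$ and all $x$,
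\[
\Pb(\text{no free site lies within distance }C_1\ell\text{ of }x)\le e^{-\kappa\ell}.
\]
\end{Lemm}

\begin{proof}
If $\ell\ge L$, the event is empty. Otherwise let $Q$ be a cube of $k=\ell^d$ cells containing $x$. It has at least $k$ more sites in $A$ than in $B$. If it has no free site, at least $k$ lower arcs run from $Q^c$ to $Q$. The starting points and ends of $k$ such arcs form a marking of weight at least $2^{-k}$. By Proposition \ref{Ineq} (i), the probability is at most
\[
\frac{(2W)^k}{k!}\le\Big(\frac{2eW}{\ell^d}\Big)^{\ell^d},\qquad W=\sum_{y\notin Q}\sum_{a\in Q}G_{ya}(0).
\]
At most $C\ell^{d-1/2}$ sites of $Q$ lie within distance $\sqrt\ell$ of $Q^c$. Theorem \ref{Sum} therefore gives $W\le C(\ell^{d-1/2}+\ell^{d-\delta'/2})$. Thus $W/\ell^d\to0$ uniformly in $L$.
\end{proof}

\subsection{Decay of Old Arcs}

For $t\ge0$, call a lower arc of level $t$ \textbf{old} if it reaches level $0$. Let $\nu(t)N$ be the expected number of old arcs.

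\begin{Lemm}\label{Old}
For every $\kappa>0$ and all $t\ge1$, we have $\nu(t)\le C_\kappa t^{-\kappa}$.
\end{Lemm}

\begin{proof}
For $t'>t$, each old arc of level $t'$ contains an old arc of level $t$. So the number of old arcs decreases at least by the number that are absorbed. In particular, $\nu$ is nonincreasing.

Condition on the links below level $t$. Suppose an old arc starts at $b$, and a free site $u$ lies within distance $C_1\ell$ of $b$. Let $u=x_0,\dots,x_r=b$ be a shortest path. Put $h_1=r$. For $1\le i<r$, put $h_{i+1}=h_i+1$ if $x_i\in A$, and $h_{i+1}=h_i-1$ if $x_i\in B$. Then $1\le h_i\le2r-1$, and any times $t_i\in I_i:=(t+h_i,t+h_i+1)$ satisfy \eqref{zig}. Consider the vertical segments
\begin{gather*}
\{x_0\}\times(t,t+h_1+1),\qquad \{x_r\}\times(t,t+h_r+1),\\
\{x_i\}\times\operatorname{conv}(I_i\cup I_{i+1})\quad(0<i<r).
\end{gather*}
Their total length is at most $5r$. By Theorem \ref{Path} (ii), no link touches them with conditional probability at least $e^{-Cr}$. In that case add the links $(\{x_{i-1},x_i\},t_i)$. The string through $(u,t)$ then reaches $(b,t)$ while staying below level $t+2r$.

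By Theorem \ref{Path} (iii), the arc is therefore absorbed at level $t+2C_1\ell$ with conditional probability at least $e^{-C_2\ell}$. The constant $C_2$ does not depend on $\kappa$. Together with Lemma \ref{Void}, this yields
\[
\nu(t+2C_1\ell)\le\nu(t)-e^{-C_2\ell}\big(\nu(t)-e^{-\kappa\ell}\big)\qquad(\ell\ge\ell_\kappa).
\]
Iterating from $\nu(0)\le1$, we get
\[
\nu(t)\le e^{-\kappa\ell}+\exp\Big(-\Big\lfloor\frac t{2C_1\ell}\Big\rfloor e^{-C_2\ell}\Big).
\]
For large $t$ choose $\ell=\lfloor(\log t)/(2C_2)\rfloor$. Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\subsubsection*{Completion of the Proof of Theorem \ref{Decay}}
By \eqref{Gvw}, $G_{xy}(t)$ is at most the probability $q_y$ that $(y,0)$ lies on an old arc of level $t$. Let $n_\alpha$ be the number of points that the old arc $\alpha$ has on level $0$. Then $\sum_\alpha n_\alpha^2$ is at most the number of ordered pairs of sites on a common strand. By \eqref{Gvw}, this number has expectation
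\[
N+2\sum_{y\ne y'}G_{yy'}(0)\le2KN .
\]
The Cauchy--Schwarz inequality gives
\[
\sum_yq_y=\Ex\sum_\alpha n_\alpha\le N\sqrt{2K\nu(t)} .
\]
By translation invariance, $G_{xy}(t)\le n_0\sqrt{2K\nu(t)}$. Theorem \ref{Sum} and Lemma \ref{Old} finish the proof. \qed

\section{Proof of Theorem \ref{Plateau}}\label{SecPlateau}

Let $H_h=H-h(S^{(3)}_{\rm tot}-S_0)$, so that $H_h\Omega=0$. On the $M$-subspace, $H_h\ge h$ if $M<S_0$. By Theorem \ref{Gap}, $H_h\ge\gamma-h$ there if $M>S_0$. By Theorem \ref{ThmLM}, $\Omega$ is thus the unique ground state. It remains to exclude low excited states with $M=S_0$.

Suppose the lowest positive eigenvalue $\varepsilon$ of $H_h$ is less than $\min\{h,\gamma-h\}$. Its eigenspace then lies in the $S_0$-subspace. Let $\phi_1,\dots,\phi_n$ be a real orthonormal basis of it.

Identify the basis vector whose down spins form the set $D$ with the monomial $z^D=\prod_{x\in D}z_x$. The functions $g_j=\phi_j/\Omega$ are then rational and homogeneous of degree $0$. Consider
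\[
\mathcal K_t(z,z')=\sum_{D,D'}\la D|e^{-tH_h}|D'\ra\,z^Dz'^{D'} .
\]
This is the result of applying $e^{-tH_h}$, in the variables $z$, to the stable polynomial $\prod_x(1+z_xz'_x)$. The field only rescales $z$ by a positive number. So $\mathcal K_t$ is stable by Lemma \ref{Preserve}. It follows that $\operatorname{Re}\partial_{z_x}\log\mathcal K_t\ge0$ wherever all variables have nonnegative real part and $\mathcal K_t\ne0$.

Fix $a\in\R^{\Lambda_L}$ with $\Omega(a)\ne0$, and let $t$ be large. At $z=z'=ia$ the number $\mathcal K_t$ is real and nonzero, and $\partial_{z_x}\log\mathcal K_t$ is purely imaginary. Moving $z'_x$ into the right half-plane, we see that
\[
\operatorname{Re}\,\partial_{z'_x}\partial_{z_x}\log\mathcal K_t\,(ia,ia)\ge0 .
\]
On the other hand, uniformly in a complex neighborhood of this point,
\[
\log\mathcal K_t=\log\Omega(z)+\log\Omega(z')+e^{-t\varepsilon}\sum_jg_j(z)g_j(z')+o(e^{-t\varepsilon})\qquad(t\to\infty).
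\]
By homogeneity, $\partial_xg_j(ia)=-i\,\partial_xg_j(a)$. Hence $-\sum_j(\partial_xg_j(a))^2\ge0$. This holds for all $x$ and all such $a$, so each $g_j$ is constant. That contradicts $\phi_j\perp\Omega$. \qed

\section{Concluding Remarks}\label{SecRem}

\begin{itemize}
\item The proof gives no useful numerical value of $\gamma$. For the alternating spin-$(S,s)$ chain with unit coupling, linear spin-wave theory gives the gap $2(S-s)$ \cite{YBM}. We do not know whether this is a lower bound.
\item Periodicity enters through spatial averaging, most importantly in Proposition \ref{Diam} and in \eqref{s5}. We have not treated disordered couplings or open boundaries.
\item Lieb's theorem \cite{Lieb89} gives the ground state spin of the half-filled Hubbard model on an unbalanced bipartite lattice. The corresponding gap problem is not addressed here, because the fermionic path integral has signs.
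\end{itemize}

\appendix

\section{Proof of Theorem \ref{Path}}\label{AppA}

Let $\Pb_0$ be the Poisson process of links on $[-\beta,\beta]$ with intensities $\lambda_e$. Define $\Pb_\beta$ to have density proportional to $2^{\#\text{loops}}$ with respect to $\Pb_0$. Let $\Theta$ be the N\'eel vector, with spins up on $A$ and down on $B$.

Up to a constant, $e^{-2\beta H}$ is the $\Pb_0$-average of the time-ordered product of the operators $T_e$ at the links. Insert the product basis between the factors, and call a spin \emph{flipped} if it differs from its value in $\Theta$. The nonzero entries of $T_e$ equal $1$. They express that being flipped is constant along strands. In the direction of a strand, $\sigma^-$ starts a flipped stretch and $\sigma^+$ ends one, on both sublattices.

With $\Theta$ at times $\pm\beta$, both ends of an open strand are unflipped. A loop admits two spin assignments if it has no insertion, and one if its insertions alternate. Place the terminal sinks at $A\times\{\beta\}$, with variable $g_\infty$, and treat open strands as strings in the definition of a marking. The finite-$\beta$ version of $\mathcal Z$ is then
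\begin{equation}\label{Zb}
\mathcal Z_\beta=\frac{\big\la\Theta,\ \prod_{a\in A}(1+g_\infty\sigma^+_a)\;e^{-\beta H}\,\mathcal O\,e^{-\beta H}\Theta\big\ra}{\la\Theta,e^{-2\beta H}\Theta\ra},
\end{equation}
where $\mathcal O$ is the time-ordered product of all factors $1+f(v)\sigma^-(v)$ and $1+g(w)\sigma^+(w)$ at finite times. By the Mecke formula for $\Pb_0$, summing over the links on $e$ during $I$ inserts $\lambda_e\int_IT_e(t)\,dt$.

Adding a link exchanges the continuations of the two strands that arrive at it. It therefore changes the number of loops by at most one, and the density by a factor in $[\frac12,2]$. The upper bound gives (ii) for $\Pb_\beta$. Here we use the comparison theorem \cite{GK}: a point process whose conditional (Papangelou) intensity is bounded by that of a Poisson process is stochastically dominated by it. The lower bound and the Mecke formula give
\[
\Ex_\beta\int\phi\big(\omega\cup\{(e_i,t_i)\},\mathbf t\big)\,d\mathbf t\le C^r\,\Ex_\beta\sum_{\mathbf t:\ \text{all }(e_i,t_i)\in\omega}\phi(\omega,\mathbf t)\qquad(\phi\ge0).
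\]
This inequality implies (iii), since there the added links can be recovered from the new configuration.

Now let $\beta\to\infty$ with $L$ fixed. By Theorem \ref{ThmLM}, $e^{-\beta H}\Theta$ converges to a positive multiple of $\Omega$. So the law of the links in a bounded time interval converges in total variation. The limiting density is proportional to $\la\Omega,(\prod T_e)\Omega\ra$, with the factors in time order. This defines $\Pb$ and shows its invariance properties. The inequalities behind (ii) and (iii) pass to the limit for functions of the links in a bounded time interval, and then extend to all measurable functions.

Call a time interval a \emph{barrier} if no strand traverses it from top to bottom. Some finite sequence of links produces a barrier. Indeed, upward traversals always outnumber downward ones by $|A|-|B|>0$. If there is a downward traversal, add a zigzag above all existing links that leads an upward traversal into it. This reduces the number of downward traversals, and we repeat.

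The density bounds show that each unit interval is a barrier with conditional probability at least some $c_L>0$, given all other links. This bound is uniform in $\beta$. So $\Pb$-almost surely there are barriers at arbitrarily large positive and negative times, and every strand is a loop or a string. This proves (i).

The markings of finitely many points are determined by the links between a barrier below them and a barrier above them. Hence $\mathcal Z_\beta\to\mathcal Z$ coefficientwise. The same holds with a link count as an extra factor, which is uniformly integrable by (ii). Taking the limit in \eqref{Zb} with $g_\infty=0$ proves (iv). \qed

\section{Proof of Proposition \ref{Stable}}\label{AppB}

Identify vectors with polynomials of degree at most one in each $z_x$, as in Section \ref{SecPlateau}. We use the sufficiency part of the Borcea--Br\"and\'en theorem \cite[Theorem 1.1]{BB}, rotated to the right half-plane. It states that a linear operator $T$ on this space maps stable polynomials to stable polynomials or to zero, provided its \emph{symbol} $T\big[\prod_x(z_x+w_x)\big]$ is stable in $(z,w)$.

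\begin{Lemm}\label{Preserve}
The operators $e^{-tH}$ with $t\ge0$, and $1+\alpha\sigma_x^\pm$ with $\operatorname{Re}\alpha>0$, map stable polynomials to stable polynomials.
\end{Lemm}

\begin{proof}
These operators are invertible, so the value zero does not occur. We omit from each symbol the factors belonging to unaffected sites.

The symbol of $1+\alpha\sigma^+_x$ is $z_x+w_x+\alpha$. The symbol of $1+\alpha\sigma^-_x$ is $z_xw_x(z_x^{-1}+w_x^{-1}+\alpha)$. Both are stable.

For $e=\{a,b\}$ and $\epsilon>0$, the symbol of $1+\epsilon T_e$ is
\[
(p_1+q_1)(p_2+q_2)+\epsilon(p_1+q_2)(p_2+q_1).
\]
Here $(p_1,q_1,p_2,q_2)=(z_a,w_a,z_b,w_b)$ for an edge within a sublattice, and $(z_a,w_a,w_b,z_b)$ otherwise. A zero would mean $\mathfrak m(p_1)/\mathfrak m(p_2)=-\epsilon$, where $\mathfrak m(\zeta)=(\zeta+q_1)/(\zeta+q_2)$. But $\mathfrak m$ maps the right half-plane onto a disc or a point, and the image does not contain $0$. By convexity, no two of its values have a negative ratio. So this symbol is stable as well.

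Each $e^{sT_e}$ with $s>0$ is a positive multiple of some $1+\epsilon T_e$. The Trotter formula and Hurwitz's theorem give the claim for $e^{-tH}$.
\end{proof}

The vector $\Theta$ is the stable monomial $z^B$. By Lemma \ref{Preserve}, the vector paired with $\Theta$ in the numerator of \eqref{Zb} is a stable polynomial in $(z,f,g)$. Pairing with $\Theta$ amounts to differentiating in $z_b$ for all $b\in B$ and then setting $z=0$. By the Gauss--Lucas and Hurwitz theorems, the result is stable or zero. It is not zero, because $\mathcal Z_\beta$ has constant term $1$. For the same reason, Hurwitz's theorem shows that stability survives the limit $\beta\to\infty$ and the setting of variables to zero. \qed

\end{document}
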